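\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=black, citecolor=black}

\numberwithin{equation}{subsection}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{quest}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{setup}[subsection]{Setup}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Proj}{Proj}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\bir}{\dashrightarrow}
\newcommand{\wt}{\widetilde}
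\newcommand{\rddown}[1]{\left\lfloor{#1}\right\rfloor}
\newcommand{\rdup}[1]{\left\lceil{#1}\right\rceil}
\newcommand{\head}[1]{\par\bigskip{\textbf{\sffamily{#1}}}}

\title[Pointwise effectivity of Iitaka fibrations]
{Pointwise effectivity of Iitaka fibrations and rational curves of small degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is a number $m$ depending only on $d$ such that, on every smooth complex
projective variety $W$ of dimension $d$, the system $|mK_W|$ is free and defines the Iitaka
fibration near each point which lies on no rational curve and at which the fibration is smooth.
For varieties not of general type the proof uses the recently announced abundance and
uniform index theorems. We prove a similar result for polarized pairs of general type.
The latter comes from an effective base point free theorem for ample Weil divisors in which
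the global Cartier index is replaced by the least degree of a rational curve through the given point.
In particular, rational curves compute small Seshadri constants of canonical divisors
up to a factor depending only on the dimension.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

All varieties in this paper are defined over $\C$.

\head{Iitaka fibrations at a given point.}
Let $W$ be a smooth projective variety of dimension $d$ with $\kappa(W)\ge 0$.
Its canonical ring is finitely generated \cite{BCHM}, so its Iitaka fibration has a distinguished model
$$
\iota\colon W\bir Z=\Proj\bigoplus_{m\ge 0}H^0(W,mK_W).
$$
Birkar and Zhang \cite[Theorem 1.2]{BZ} proved that $|mK_W|$ recovers $\iota$ birationally for a number
$m$ depending only on $d$ and two invariants of the general fibre. According to the recent preprint
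\cite{HLS}, which follows the announcement of abundance \cite{O1} and of the index conjecture \cite{O2},
one can take $m$ to depend on $d$ alone.

These theorems concern the general point of $W$. They do not say where the base points of $|mK_W|$ are,
nor on which set the pluricanonical map agrees with $\iota$. The effective base point free theorems
do concern every point, but their bounds involve the Cartier index of the canonical model, which is
unbounded from dimension three on. So one is led to the following question.

\begin{quest}
At which points of $W$ does a pluricanonical system of degree depending only on $d$ define the
Iitaka fibration?
\end{quest}

Two obstructions are already visible on surfaces. The first is given by rational curves, such as the
exceptional curve of a blowup. The second is given by multiple fibres. For example, let
$W=(C\times E)/\mu_r$, where $\mu_r$ acts faithfully with a fixed point on a curve $C$ of genus at
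least two, and faithfully by translations on an elliptic curve $E$. Then $W$ has no rational curves, but the
fibre over the fixed point lies in the base locus of $|mK_W|$ unless $r$ divides $m$.
Our first result says that in every dimension, rational curves and critical points of $\iota$
are the only obstructions.

\begin{thm}\label{t-iitaka}
For each natural number $d$ there is a natural number $m(d)$ with the following property.
Let $W$ be a smooth projective variety of dimension $d$ which is not uniruled, and let $W^\circ$ be
the set of closed points $x\in W$ such that
\begin{itemize}
\item[(i)] no rational curve passes through $x$, and
\item[(ii)] $\iota$ is smooth at $x$.
\end{itemize}
If $m(d)$ divides $m$, then $|mK_W|$ has no base point in $W^\circ$. Moreover, the map it defines
is $\psi\circ\iota$, where $\psi\colon Z\bir\PP^N$ is injective on $\iota(W^\circ)$ and is an
immersion at each point of $\iota(W^\circ)$.
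\end{thm}

We will see that (i) forces $\iota$ to be a morphism near $x$, so (ii) makes sense.
The proof uses three results from the preprints \cite{O1,HLS}, which we state in Theorem \ref{t-recent}.
The other results of this introduction do not use them.

Here is some related earlier work:

$\bullet$ for surfaces of general type, $|5K_W|$ is an embedding away from rational curves \cite{Bo},

$\bullet$ when the canonical model is of general type and has bounded index, effective freeness
follows from \cite{Ko93} (see also \cite{AS}),

$\bullet$ when $W$ is of general type, the statement at general points is due to
Hacon and M\textsuperscript{c}Kernan, Takayama, and Tsuji \cite{HM,Ta06,Ts},

$\bullet$ when $W$ is of general type, the stable and augmented base loci of $K_W$ are
uniruled \cite{Ta08,BBP}; this gives the conclusion of the theorem with $m$ depending on $W$.

\head{Polarized pairs of general type.}
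The next result is the pointwise form of \cite[Theorem 1.3]{BZ}.

\begin{thm}\label{t-polarized}
Let $\Lambda$ be a DCC set of nonnegative real numbers and let $d,r$ be natural numbers.
There is a natural number $m(\Lambda,d,r)$ with the following property. Assume that
\begin{itemize}
\item[(i)] $(X,B)$ is a projective lc pair of dimension $d$ with coefficients in $\Lambda$,
\item[(ii)] $rM$ is a nef Cartier divisor, and
\item[(iii)] $K_X+B+M$ is big.
\end{itemize}
Let $X^\circ$ be the set of smooth points of $X\setminus\Supp B$ which lie on no rational curve of $X$.
If $m(\Lambda,d,r)$ divides $m$, then $|\rddown{m(K_X+B+M)}|$ is free at the points of $X^\circ$
and separates points and tangent vectors there.
\end{thm}

If $X$ is smooth and $B=M=0$, the conclusion holds for every $m$ beyond a bound depending only on $d$.

\head{Effective base point freeness for Weil divisors.}
Theorem \ref{t-polarized} is deduced from a more precise statement, which shows that only
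rational curves of small degree matter.

\begin{thm}\label{t-bpf}
For each natural number $d$ there is a number $c(d)$ with the following property. Assume that
\begin{itemize}
\item[(i)] $(X,B)$ is a projective klt pair of dimension $d$, with $B$ a $\Q$-divisor,
\item[(ii)] $H$ is an ample $\Q$-Cartier integral divisor and $H-(K_X+B)$ is nef,
\item[(iii)] $x_1,\dots,x_l$ are distinct closed points at which $H$ is Cartier, and
\item[(iv)] $\lambda\in(0,1]$, and $H\cdot C\ge\lambda$ for each rational curve $C$ through one of the $x_i$.
\end{itemize}
Let $s_i\ge 0$ be integers, with $s_i=0$ if $X$ is singular at $x_i$. Then
$$
H^0(X,mH)\to\bigoplus_i\OO_X(mH)\otimes\OO_X/\mm_{x_i}^{s_i+1}
$$
is surjective for every integer $m\ge\frac{c(d)}{\lambda}\sum_i(s_i+1)$.
\end{thm}

There is no assumption on the coefficients of $B$, on the minimal log discrepancies of $(X,B)$,
or on the Cartier index of $H$ at other points.

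To see that the dependence on $\lambda$ is the right one, let $\ell(H,x)$ be the least degree
$H\cdot C$ of a rational curve $C$ through $x$, or $\infty$ if there is no such curve. Let
$\varepsilon(H,x)=\inf H\cdot\Gamma/\mult_x\Gamma$ be the Seshadri constant, where $\Gamma$ runs over
all curves through $x$.

\begin{cor}\label{c-seshadri}
Assume {\rm(i)} and {\rm(ii)} of Theorem \ref{t-bpf}. If $H$ is Cartier at $x$, then
$$
\frac{1}{c(d)}\min\{1,\ell(H,x)\}\le\varepsilon(H,x)\le\ell(H,x).
$$
\end{cor}

For $H=K_X$ on a canonical model, this is a form of bend and break for $K_X$-positive curves.
Any curve through a Gorenstein point whose canonical degree is small compared with its multiplicity
produces a rational curve of comparably small degree through the same point.

\head{What is not proved.}
The constants are not explicit, because they come from Birkar's theorem on polarized varieties \cite{Bi}.
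Theorem \ref{t-iitaka} takes the effective Iitaka theorem as an input and does not reprove it.
It says nothing at critical points of $\iota$. Finally, we do not bound the dimension of the locus
covered by rational curves of small degree. In particular, we do not show that a pluricanonical
system of bounded degree on a canonical model has no fixed divisor.

\head{About this paper.}
Section 2 collects the results we quote. In Section 3 we prove a birationality criterion for
ample divisors whose denominators are unbounded but are controlled by a boundary.
In Section 4 we show that adjunction produces such a boundary, and we lift sections.
In Section 5 we apply this to components of base loci, and in Section 6 we remove these components.
The main results are proved in Section 7.

\head{A few words about the proof.}
The overall scheme is that of Koll\'ar's effective base point free theorem \cite{Ko93}.
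We turn a component $V$ of the base locus of $|mH|$ into an lc centre, find sections of a bounded
multiple of $H|_V$, and lift them. When $H$ is Cartier, the sections come from the Hilbert polynomial.
Here $H|_V$ has arbitrarily large denominators, and a bounded multiple may have no sections at all.

Kawamata's subadjunction \cite{Ka98} gives $cH|_V\sim_\Q K_V+B_V+M_V$ with $c$ bounded.
A twisted form of his proof that $B_V\ge0$ shows that a prime divisor along which $H|_V$ has
denominator $r$ has coefficient at least $1-\frac1r$ in $B_V$. The idea of controlling denominators by
adjunction appears in \cite{Bi}, for centres through a general point.
If $V$ is not covered by rational curves of small degree, then $K_V+cH|_V$ is pseudo-effective, so
$B_V$ is bounded above by a bounded multiple of $H|_V$. We can then absorb all the denominators and
apply \cite[Theorem 1.1]{Bi}.

For Theorem \ref{t-iitaka} this is not enough. The base $Z$ may be covered by rational curves even when
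$W$ has none. In this case we take a pluricanonical form of bounded degree on the preimage of $V$.
It descends to an effective divisor on $V$ which vanishes to a definite order wherever $B_V$ has
coefficient close to $1$. This divisor replaces the pseudo-effectivity of $K_V+cH|_V$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\head{Notation and conventions.}
We follow \cite{KM} for pairs and the minimal model program (MMP).
\begin{itemize}
\item Divisors have rational coefficients, except for $B$ in Theorem \ref{t-polarized}.
We write $\{D\}=D-\rddown{D}$, and $a(P,X,B)$ for the log discrepancy of a prime divisor $P$ over $X$.
In a sub-pair the boundary may have negative coefficients.
\item For a $\Q$-Cartier divisor $H$, the space $H^0(H)$ consists of $0$ and the rational functions $u$
with $\Div(u)+H\ge0$. The system $|H|$ is the set of the resulting divisors $\Div(u)+H$.
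\item We consider base loci of subsystems of $|mH|$ only on the open set where $H$ is Cartier.
A \emph{component} of a base locus means the closure of an irreducible component.
\item We say $|mH|$ is \emph{birational on} a subvariety $V$ meeting this open set if $V$ is not in the base
locus and is mapped birationally onto its image. For a point $V$, this just says that it is not a base point.
\item If $P$ is a prime divisor, $r_P(H)$ is the denominator of its coefficient in $H$. We put
$$
B_H=\sum_P\Big(1-\frac1{r_P(H)}\Big)P.
$$
\end{itemize}

\head{Rational curves.}

\begin{lem}\label{l-mmp}
Let $(W,\Theta)$ be a projective $\Q$-factorial klt pair. Let $W\bir X$ be a finite sequence of steps of
an MMP on $K_W+\Theta$, possibly followed by the birational contraction from a minimal model onto the lc model.
If $x\in W$ lies on no rational curve, then $W\bir X$ is an isomorphism near $x$, and the image of $x$
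lies on no rational curve.
\end{lem}
\begin{proof}
The exceptional locus of each contraction involved is covered by rational curves \cite{Ka91}.
If the first few steps are isomorphisms near $x$, a rational curve through the image of $x$ transforms to
one through $x$. So the image of $x$ avoids the exceptional locus of the next step.
\end{proof}

\begin{lem}\label{l-psef}
Let $H$ be an ample divisor on a projective variety, and let $x$ be a closed point with $\ell(H,x)\ge1$.
Let $V$ be a subvariety of dimension $k>0$ through $x$, let $\wt V\to V$ be a resolution, and let $\wt H$ be
the pullback of $H$. Then $K_{\wt V}+2k\wt H$ is pseudo-effective.
\end{lem}
\begin{proof}
Otherwise \cite[Theorem 0.2]{BDPP} gives a covering family of curves $\gamma$ with
$-K_{\wt V}\cdot\gamma>2k\wt H\cdot\gamma\ge0$. By the theorem of Miyaoka and Mori \cite[II.5.8]{Ko96},
through a general point of $\wt V$ there is a rational curve $C$ with
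$$
\wt H\cdot C\le 2k\,\frac{\wt H\cdot\gamma}{-K_{\wt V}\cdot\gamma}<1.
$$
These curves are not contracted in $V$. Their images form a bounded family, and their limit cycles have
rational components \cite[II.2]{Ko96}. So every point of $V$ lies on a rational curve of degree less than $1$,
a contradiction.
\end{proof}

\head{Generalized pairs and klt-trivial fibrations.}
We use generalized pairs as in \cite{BZ}, but with no upper bound on the coefficients.
Thus a \emph{generalized pair} $(V,B+M)$ is given by a resolution $\wt V$ of a normal projective variety $V$
and divisors $\wt B,\wt M$ on $\wt V$ with pushdowns $B,M$. We require that $B\ge0$, that $\wt M$ is nef,
and that $K_{\wt V}+\wt B+\wt M$ is the pullback of the $\Q$-Cartier divisor $K_V+B+M$.
We put $a(P)=a(P,\wt V,\wt B)$. We may replace $\wt V$ by any higher resolution.

Let $E\to V$ be a surjective morphism of normal projective varieties. If a prime divisor $Q$ over $E$
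does not dominate $V$, then $\ord_Q$ restricts on $\C(V)$ to $e_Q\ord_P$, for a natural number $e_Q$ and a
prime divisor $P$ over $V$. We say that $Q$ \emph{lies over} $P$ with index $e_Q$.

A \emph{klt-trivial fibration} is a contraction $\pi\colon E\to V$ of normal projective varieties with a
sub-pair $(E,\Theta)$ such that:

$\bullet$ $(E,\Theta)$ is sub-klt over the generic point of $V$,

$\bullet$ $K_E+\Theta\sim_\Q\pi^*L$ for some $\Q$-Cartier divisor $L$, and

$\bullet$ for a crepant log resolution $(E',\Theta')$, the direct image of
$\OO_{E'}(\rdup{-\Theta'})$ on $V$ has rank one.

\noindent For a prime divisor $P$ over $V$, its \emph{threshold} is
$$
t_P=\min\{a(Q,E,\Theta)/e_Q\mid Q\text{ lies over }P\}.
$$

\begin{thm}[{\cite{Ka98}, \cite[Theorem 0.2]{A04}, \cite[Theorem 3.3]{A05}}]\label{t-cbf}
For a klt-trivial fibration as above there are a resolution $\mu\colon\wt V\to V$, a divisor $\wt B$, and a
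nef divisor $\wt M$ such that $K_{\wt V}+\wt B+\wt M\sim_\Q\mu^*L$ and $t_P=a(P,\wt V,\wt B)$ for every $P$.
If the generic fibre is crepant birational to a projective pair with effective boundary, then
$\wt M$ is $\Q$-linearly equivalent to an effective divisor.
\end{thm}

\head{Vanishing and birationality.}

\begin{thm}[{\cite[Corollary 10.15]{Ko95}}]\label{t-kollar}
Let $\rho\colon Y\to Z$ be a surjective morphism of projective varieties with $Y$ smooth.
Let $G\sim_\Q K_Y+F+\rho^*A$ be an integral divisor, where $F$ has simple normal crossing support,
$\rddown{F}=0$, and $A$ is $\Q$-Cartier. Then $R^1\rho_*\OO_Y(G)$ is torsion-free.
If $A$ is ample, then $H^1(Z,\rho_*\OO_Y(G))=0$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{Bi}}]\label{t-birkar}
Given $d$ and $\epsilon,\delta>0$, there is a natural number $\mu$ with the following property.
Let $V$ be a projective $\epsilon$-lc variety of dimension at most $d$, and let $N$ be a nef and big
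divisor with $N-K_V$ pseudo-effective. Assume $N=E+R$, where $E$ is integral and pseudo-effective, and
$R\ge0$ has all its nonzero coefficients at least $\delta$. Then $|\mu N|$ defines a birational map.
\end{thm}

\begin{lem}[{\cite[Lemma 2.3.4]{HMX}, \cite[Lemma 3.1]{BZ}}]\label{l-potbir}
Let $V$ be smooth and projective of dimension at most $d$, and let $A$ be an integral divisor such that
$|A|$ defines a birational map. If $D-(2d+1)A$ is $\Q$-linearly equivalent to the sum of a nef divisor and
an effective divisor, then $|K_V+\rdup{D}|$ defines a birational map.
\end{lem}

\head{Creating lc centres.}
We use the following fact \cite[Theorem 18.22]{K+}, applied on a small $\Q$-factorialization.
If $(X,B)$ is klt, the $D_i$ are effective Cartier divisors through $x$, and $(X,B+\sum b_iD_i)$ is lc at $x$
with $b_i\ge0$, then $\sum b_i\le\dim X$.

\begin{lem}\label{l-centre}
Let $H$ be an ample divisor on a normal projective variety $Z$ of dimension at most $d$.
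Let $U\subseteq Z$ be an open set on which $H$ is Cartier, and let $(U,B_U)$ be klt.
Let $V$ be a component of the base locus of a nonempty linear subsystem of $|mH|$, and assume that $V$ meets $U$.
Then there is $0\le\Delta\sim_\Q tH$ with $t\le(d+1)m+1$ such that, near the generic point of $V$, the pair
$(U,B_U+\Delta)$ is lc and has exactly one lc place, whose centre is $V$.
\end{lem}
\begin{proof}
Let $D$ be the sum of $d+1$ general members of the subsystem. By the fact above, its lc threshold $\tau$
at the generic point of $V$ is less than $1$. By Bertini's theorem, $(U,B_U+\tau D)$ is klt off the base locus.
So $V$ is its only lc centre near the generic point of $V$. Now apply tie breaking
\cite[Proposition 8.7.1]{Ko07} near that point. This decreases $\tau$ slightly and adds an effective divisor
$\Q$-linearly equivalent to an arbitrarily small multiple of $H$.
\end{proof}

\head{Some results of \cite{O1} and \cite{HLS}.}
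The following statements are quoted from recent preprints. We need them only for Theorem \ref{t-iitaka}.

\begin{thm}\label{t-recent}
For each $d$ there are natural numbers $p$ and $N$ such that the following hold.
\begin{itemize}
\item[(1)] If $W$ is smooth, projective and not uniruled, then some MMP on $K_W$ ends with a model
whose canonical divisor is semi-ample.
\item[(2)] If moreover $\dim W\le d$, then $|pK_W|$ is nonempty and defines an Iitaka fibration.
\item[(3)] Let $(S,\Theta)\to V$ be a klt-trivial fibration with $\dim S\le d$ and $p(K_S+\Theta)\sim0$.
Assume that $\Theta$ is vertical over $V$ and that the generic fibre has canonical singularities.
Then $Nt_P\in\Z$ for every prime divisor $P$ over $V$.
\end{itemize}
\end{thm}

Part (1) is the existence of good minimal models \cite{O1}, combined with \cite{BDPP} and \cite{La}.
Part (2) is effective nonvanishing together with the effective Iitaka theorem \cite{HLS}.
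Part (3) is the uniform bound on the Cartier index of the moduli part \cite{HLS}. Indeed, for the
trivialization given by $p(K_S+\Theta)\sim0$, the moduli part on a resolution $\wt V$ is
$-K_{\wt V}-\sum(1-t_P)P$. The earlier bound of Fujino and Mori \cite{FM} depends also on a Betti number.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Effective birationality with unbounded denominators}

In this section we find the sections which will later be lifted from lc centres.
The generalized pair below need not be generalized lc.

\begin{prop}\label{p-bir}
Given natural numbers $d,c,n$ with $n\ge2$, there is a natural number $b$ with the following property.
Let $(V,B+M)$ be a generalized pair with $0<\dim V\le d$, and let $H$ be an ample divisor such that
$$
K_V+B+M\sim_\Q cH\qquad\text{and}\qquad B\ge B_H.
$$
Let $\wt H$ be the pullback of $H$ to $\wt V$. Assume one of the following:
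\begin{itemize}
\item[(i)] $K_{\wt V}+c\wt H$ is pseudo-effective, or
\item[(ii)] there is $0\le\Xi\sim_\Q cH$ such that $\ord_P\Xi\ge\frac2n-a(P)$ for every prime divisor $P$ over $V$.
\end{itemize}
Then for each integer $m\ge b$, the rational functions $u$ satisfying
\begin{equation}\label{e-adjoint}
\ord_P(u)+m\ord_P(H)+a(P)>0\quad\text{for every $P$ over $V$}
\end{equation}
define a birational map of $V$.
\end{prop}
\begin{proof}
\emph{Step 1.}
We construct a model with bounded singularities.
We may assume that the supports of $\wt B$ and $\wt H$ together with the exceptional divisors of
$\wt V\to V$ have simple normal crossings. Passing to a higher resolution preserves (i).
Let $S$ be the sum of the prime divisors $P$ on $V$ with $r_P(H)>n$. Then $B\ge(1-\frac1n)S$.
Let $\wt S$ be the birational transform of $S$ plus the reduced exceptional divisor.

By \cite{BCHM}, the klt pair $(\wt V,(1-\frac1n)\wt S)$ has a $\Q$-factorial minimal model $V'$ over $V$.
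Denote the pushdowns of $\wt S,\wt B,\wt M,\wt H$ by $S',B',M',H'$.
The MMP does not decrease log discrepancies, so $(V',(1-\frac1n)S')$ is $\frac1n$-lc, and hence so is $V'$.
The divisor $H'$ is the pullback of $H$, so it is nef and big. Moreover, $M'$ is pseudo-effective and
$$
K_{V'}+B'+M'\sim_\Q cH'.
$$
Since $S'$ contains every divisor exceptional over $V$, the divisor $n!H'$ is integral outside $S'$.

\medskip\emph{Step 2.}
We show that $B'\ge(1-\frac1n)S'$. Take a common resolution, with morphisms $\alpha$ to $\wt V$ and
$\beta$ to $V'$, and put
$$
G=\alpha^*(K_{\wt V}+\wt B)-\beta^*\big(K_{V'}+(1-\tfrac1n)S'\big).
$$
Over $V$ we have $-G\equiv\alpha^*\wt M+\beta^*(K_{V'}+(1-\frac1n)S')$, which is nef over $V$.
The pushdown of $G$ to $V$ is $B-(1-\frac1n)S\ge0$. So $G\ge0$ by the negativity lemma, and
$\beta_*G=B'-(1-\frac1n)S'$ is effective.

\medskip\emph{Step 3.}
We show that $2cnH'-S'$ is pseudo-effective. In case (i), the divisor
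$$
2cH'-B'\sim_\Q(K_{V'}+cH')+M'
$$
is pseudo-effective, and $B'\ge\frac1nS'$ by Step 2. In case (ii), Step 2 gives $a(P)\le\frac1n$ for each
component $P$ of $S'$. Thus the pullback of $\Xi$ to $V'$ is at least $\frac1nS'$. The claim follows in both cases.

\medskip\emph{Step 4.}
Put $j=4cn\cdot n!$ and $N=jH'$. Write $N=E+R$, where
$$
E=\rddown{N}-S'\qquad\text{and}\qquad R=\{N\}+S'.
$$
The fractional part $\{N\}$ is supported on $S'$. So the nonzero coefficients of $R$ are at least $1$,
and $E\ge N-2S'$. By Step 3, $E$ is pseudo-effective. Also
$$
N-K_{V'}\sim_\Q(j-c)H'+B'+M'
$$
is pseudo-effective. By Theorem \ref{t-birkar}, there is a natural number $q$ depending only on $d,c,n$
such that $|qH'|$ defines a birational map. As $H^0(qH')=H^0(qH)=H^0(q\wt H)$, so does $|\lfloor q\wt H\rfloor|$.

\medskip\emph{Step 5.}
Put $b=c+(2d+1)q$. For $m\ge b$ let
$$
D=m\wt H-K_{\wt V}-\wt B\sim_\Q(m-c)\wt H+\wt M.
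$$
By Lemma \ref{l-potbir}, the divisor $K_{\wt V}+\rdup{D}=\lceil m\wt H-\wt B\rceil$ defines a birational map.
Let $u$ be a nonzero section of it and put $F=\{\wt B-m\wt H\}$. Then $\Div(u)+m\wt H-\wt B\ge-F$.
Hence for every $P$ over $V$,
$$
\ord_P(u)+m\ord_P(H)+a(P)\ge a(P,\wt V,F)>0,
$$
because $(\wt V,F)$ is klt.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Adjunction and lifting of sections}

In this section we show that the inequality $B\ge B_H$ of Proposition \ref{p-bir} holds on lc centres,
and that the functions produced there can be lifted. We work over a base, so as to treat Iitaka
fibrations at the same time. For $X=Z$ and $H=0$, parts (1) and (2) of the proposition below
are Kawamata's argument in \cite{Ka98}.

\begin{defn}\label{d-good}
Let $g\colon X\to Z$ be a contraction of normal projective varieties, and let $\Theta\ge0$ be a divisor with
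$K_X+\Theta\sim_\Q g^*L$ for a $\Q$-Cartier divisor $L$. Take a log resolution $f\colon Y\to X$ and write
$K_Y+\Theta_Y=f^*(K_X+\Theta)$. For a component $E$ of $\Theta_Y$ with coefficient $1$, put
$\Theta_E=(\Theta_Y-E)|_E$. We call $E$ a \emph{good place over} a subvariety $V\subsetneq Z$ if $E$ maps onto $V$
and $(E,\Theta_E)$ is sub-klt over the generic point of $V$.
\end{defn}

Passing to a higher log resolution replaces $(E,\Theta_E)$ by a crepant model, so the notion does not
depend on $Y$. We write $V^\nu$ for the normalization of $V$.

\begin{prop}\label{p-adj}
Let $E$ be a good place over $V$. Let $H$ be a $\Q$-Cartier divisor on $Z$ such that $g^*H$ is integral and
$V\not\subseteq\Supp H$, and let $H_V$ be its pullback to $V^\nu$. Then the following hold.
\begin{itemize}
\item[(1)] The induced morphism $\pi\colon(E,\Theta_E)\to V^\nu$ is a klt-trivial fibration.
\item[(2)] Its thresholds satisfy $t_P\le1/r_P(H_V)$ for each prime divisor $P$ on $V^\nu$.
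\item[(3)] Let $m$ be an integer with $mH-L$ ample. If $0\neq u\in\C(V)$ satisfies
$\ord_P(u)+m\ord_P(H_V)+t_P>0$ for every $P$ over $V^\nu$, then $u$ is the restriction of an element of $H^0(Z,mH)$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1.}
Let $\rho=g\circ f$. We may assume that $\Supp\Theta_Y\cup\Supp\rho^*H$ has simple normal crossings.
For $k\in\Z$ put
$$
G_k=\rdup{k\rho^*H-\Theta_Y}\sim_\Q K_Y+\{\Theta_Y-k\rho^*H\}+\rho^*(kH-L).
$$
The coefficient of $E$ in $G_k+E$ is zero, and
$$
A_k:=(G_k+E)|_E=\rdup{k\pi^*H_V-\Theta_E}.
$$
By Theorem \ref{t-kollar}, $R^1\rho_*\OO_Y(G_k)$ is torsion-free. On the other hand, $\rho_*\OO_E(A_k)$
is supported on $V\ne Z$. So the sequence
\begin{equation}\label{e-seq}
0\to\rho_*\OO_Y(G_k)\to\rho_*\OO_Y(G_k+E)\to\rho_*\OO_E(A_k)\to0
\end{equation}
is exact. Its last nonzero map is restriction of rational functions.

Since $g^*H$ is integral and $\Theta\ge0$, we have $f_*(G_k+E)\le kg^*H$. As $g$ is a contraction, this gives
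\begin{equation}\label{e-incl}
\rho_*\OO_Y(G_k+E)\subseteq g_*\OO_X(kg^*H)=\OO_Z(\rddown{kH}).
\end{equation}

\medskip\emph{Step 2.}
Take $k=0$ and localize at the generic point of $V$. By \eqref{e-seq} and \eqref{e-incl}, every section of
$A_0=\rdup{-\Theta_E}$ there is the restriction of a regular function on $Z$, so it lies in $\C(V)$.
As $A_0\ge0$ over the generic point, $\pi$ is a contraction and $\pi_*\OO_E(A_0)$ has rank one.
By adjunction, $K_E+\Theta_E$ is $\Q$-linearly equivalent to the pullback of $L$. This proves (1).

\medskip\emph{Step 3.}
Let $0\ne u\in\C(V)$ and let $Q$ be a prime divisor on $E$. The coefficient of $Q$ in $\Div(\pi^*u)+A_k$
is an integer. Hence it is nonnegative as soon as
$$
\ord_Q(\pi^*u)+k\ord_Q(\pi^*H_V)+a(Q,E,\Theta_E)>0.
$$
This holds if $Q$ dominates $V$, because $E$ is a good place. If $Q$ lies over $P$, then
$a(Q,E,\Theta_E)\ge e_Qt_P$, so it holds provided that
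\begin{equation}\label{e-local}
\ord_P(u)+k\ord_P(H_V)+t_P>0.
\end{equation}
In the situation of (3) we thus have $\pi^*u\in H^0(E,A_m)$. Moreover, $H^1(Z,\rho_*\OO_Y(G_m))=0$ by
Theorem \ref{t-kollar}. So (3) follows from \eqref{e-seq} and \eqref{e-incl}.

\medskip\emph{Step 4.}
Let $P$ be a prime divisor on $V^\nu$, let $h$ be its coefficient in $H_V$, and put $r=r_P(H_V)$.
Choose integers $j,k$ with $j+kh=-\frac1r$. Suppose that $t_P>\frac1r$.

Let $\zeta$ be the generic point of the image of $P$ in $V$. Only finitely many prime divisors of $V^\nu$
map onto the closure of $\zeta$. Choose $u\in\C(V)$ with order $j$ along $P$ and very large order along the others.
Then \eqref{e-local} holds for all these divisors. By Step 3, $\pi^*u$ lies in the stalk of
$\rho_*\OO_E(A_k)$ at $\zeta$.

By \eqref{e-seq} and \eqref{e-incl}, $u$ is the restriction of a rational function $\hat u$ on $Z$ with
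$\Div(\hat u)+kH\ge0$ near $\zeta$. This divisor is $\Q$-Cartier and its support does not contain $V$.
So its pullback to $V^\nu$ is effective near the generic point of $P$. But the coefficient of $P$ in this
pullback is $j+kh<0$. This contradiction proves (2).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Birationality on components of base loci}

In this section we prove the inductive step for the main results. We treat two situations together.

\begin{setup}\label{setup}
We are given a projective klt pair $(X,B)$ of dimension $d$, a contraction $g\colon X\to Z$ with $\dim Z>0$,
an ample divisor $H$ on $Z$, and a set $Z^\circ$ of closed points of $Z$. They are of one of two kinds.

\smallskip
(A) $g$ is the identity, $H$ is integral, and $H-(K_X+B)$ is nef. The set $Z^\circ$ consists of the
points $z$ at which $H$ is Cartier and $\ell(H,z)\ge1$.

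\smallskip
(B) $X$ is terminal, $B=0$, and $g^*H\in|pK_X|$, where $p$ is as in Theorem \ref{t-recent}. The set $Z^\circ$
consists of the points $g(x)$ such that $X$ and $g$ are smooth at $x$ and no rational curve passes through $x$.

\smallskip
In both cases $g^*H$ is integral, and $K_X+B\sim_\Q g^*L_0$ with $H-L_0$ nef.
In case (B), $Z$ is smooth at each point $z=g(x)$ of $Z^\circ$, and each prime divisor through $z$ has reduced
pullback near $x$. So $H$ is integral, hence Cartier, at $z$ in this case too.
\end{setup}

\begin{prop}\label{p-step}
Given $d$ and $m$, there is a natural number $\Phi(d,m)$ with the following property.
In Setup \ref{setup}, let $V$ be a component of the base locus of a nonempty linear subsystem of $|mH|$.
If $V$ contains a point of $Z^\circ$, then $|m'H|$ is birational on $V$ for every integer $m'\ge\Phi(d,m)$.
\end{prop}
\begin{proof}
\emph{Step 1.}
Since $H$ is Cartier at the generic point of $V$, we may add a principal divisor to $H$ and assume
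$V\not\subseteq\Supp H$. Apply Lemma \ref{l-centre}. In case (A) we use the pair $(X,B)$ on the Cartier locus
of $H$. In case (B) we use the smooth part of the Cartier locus, with zero boundary.
We get $0\le\Delta\sim_\Q tH$ with $t\le(d+1)m+1$. Put
$$
\Theta=B+g^*\Delta,\qquad L=L_0+tH,\qquad c=(d+1)m+2d+1.
$$
Then $K_X+\Theta\sim_\Q g^*L$ and $cH-L$ is ample.

Suppose for the moment that there is a good place $E$ over $V$. If $V$ is a point, then
Proposition \ref{p-adj}(3) with $u=1$ shows that $V$ is not a base point of $|m'H|$ for $m'\ge c$.

If $\dim V>0$, apply Theorem \ref{t-cbf} to $(E,\Theta_E)\to V^\nu$, and add the pullback of $cH-L$ to the nef part.
By Proposition \ref{p-adj}(2), we get a generalized pair $(V^\nu,B_V+M_V)$ with
$$
K_{V^\nu}+B_V+M_V\sim_\Q cH_V,\qquad B_V\ge B_{H_V},\qquad a(P)=t_P.
$$
By Proposition \ref{p-adj}(3), the functions satisfying \eqref{e-adjoint} in degree $m'\ge c$ lift to $H^0(Z,m'H)$.

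It therefore suffices to find a good place and, if $\dim V>0$, to verify (i) or (ii) of
Proposition \ref{p-bir} with $n$ depending only on $d$.

\medskip\emph{Step 2.}
In case (A), the unique lc place given by Lemma \ref{l-centre} is a good place over $V$.
Since $c\ge2d$, condition (i) holds by Lemma \ref{l-psef}. This settles case (A).

\medskip\emph{Step 3.}
From now on we are in case (B). Choose $x$ as in the definition of $Z^\circ$ with $g(x)\in V$, and let $S$ be an
irreducible component of $g^{-1}(V)$ through $x$. As $g$ is smooth at $x$, the variety $S$ dominates $V$,
and $g$ is smooth at the generic point of $S$.

Near that point, a log resolution of $(Z,\Delta)$ pulls back to a log resolution of $(X,\Theta)$.
So $(X,\Theta)$ is lc there, and its lc places are the components of a smooth divisor, all with centre $S$.
By the connectedness theorem \cite[Theorem 5.48]{KM} there is only one of them. Call it $E$.
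It is a good place over $S$ for the identity map of $X$. If $S$ is a point, then so is $V$, and we are done.
So assume $\dim S>0$.

By Proposition \ref{p-adj}, applied to the identity of $X$ and the zero divisor, $(E,\Theta_E)\to S^\nu$ is a
klt-trivial fibration, and its thresholds on $S^\nu$ are at most $1$.
Near the generic point of $S$ there is a model of $X$ which contains $E$ and has no other exceptional divisor
\cite[Corollary 1.4.3]{BCHM}. Adjunction on that model shows that the generic fibre of $E\to S^\nu$ is crepant
birational to a projective pair with effective boundary.

So Theorem \ref{t-cbf} gives a resolution $\wt S\to S^\nu$ and divisors $B_{\wt S}$ and $M_{\wt S}\ge0$ with
$$
K_{\wt S}+B_{\wt S}+M_{\wt S}\sim_\Q(t+\tfrac1p)h^*H_V,
$$
where $h\colon\wt S\to V^\nu$ is the induced morphism. The pushdown of $B_{\wt S}$ to $S^\nu$ is effective.

\medskip\emph{Step 4.}
We show that $E$ is a good place over $V$.
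The variety $S$ is not uniruled, since no rational curve passes through $x$. By Theorem \ref{t-recent}(2) there is
$0\ne\theta\in H^0(\wt S,pK_{\wt S})$. Put
$$
\Gamma=-\tfrac1p\Div(\theta)\le0\qquad\text{and}\qquad
\Xi_S=B_{\wt S}+M_{\wt S}-\Gamma\sim_\Q(t+\tfrac1p)h^*H_V.
$$
The divisor $\Xi_S$ is numerically trivial over $S^\nu$ and has effective pushdown. So $\Xi_S\ge0$ by the
negativity lemma. It is numerically trivial on the general fibres of $h$, hence vertical over $V$.

Let $Q$ be a prime divisor over $E$ which does not dominate $S$. Say it lies over the prime divisor $R$ over $S^\nu$
with index $e$. Since $M_{\wt S}\ge0$ and $B_{\wt S}+M_{\wt S}=\Gamma+\Xi_S$, we have
\begin{equation}\label{e-compare}
a(Q,E,\Theta_E)\ge e\,a(R,\wt S,B_{\wt S})\ge e\big(a(R,\wt S,\Gamma)-\ord_R\Xi_S\big).
\end{equation}
Here $a(R,\wt S,\Gamma)\ge1$, because $\Gamma\le0$. If $Q$ dominates $V$, then $\ord_R\Xi_S=0$, so
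$a(Q,E,\Theta_E)>0$. Divisors $Q$ dominating $S$ also have positive log discrepancy, by Step 3.
Thus $E$ is a good place over $V$. By Step 1 we may now assume $\dim V>0$.

\medskip\emph{Step 5.}
We verify (ii). By Proposition \ref{p-adj}(1), $E\to V^\nu$ is a contraction. Hence so are $S^\nu\to V^\nu$ and $h$.
Since $\Xi_S$ is effective and $\Q$-linearly equivalent to a pullback, we have $\Xi_S=h^*\Xi$ for some
$0\le\Xi\sim_\Q(t+\frac1p)H_V$.

Let $\Gamma^\nu$ be the pushdown of $\Gamma$ to $S^\nu$. Then $p(K_{S^\nu}+\Gamma^\nu)\sim0$, and
$(\wt S,\Gamma)$ is a crepant model of $(S^\nu,\Gamma^\nu)$. The divisor $-\Gamma^\nu$ lies between $0$ and the
pushdown of $\Xi_S$, so it is vertical over $V$. All log discrepancies of $(S^\nu,\Gamma^\nu)$ are at least $1$,
so the generic fibre of $S^\nu\to V^\nu$ has canonical singularities.
Thus $(S^\nu,\Gamma^\nu)\to V^\nu$ is a klt-trivial fibration to which Theorem \ref{t-recent}(3) applies.
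Its thresholds $s_P$ are positive and lie in $\frac1N\Z$. Hence $s_P\ge\frac1N$ for every $P$ over $V^\nu$.

Now fix $P$ and choose $Q$ computing the threshold $t_P$ of $(E,\Theta_E)\to V^\nu$.
Then $Q$ lies over some $R$ with index $e$, and $R$ lies over $P$ with some index $e'$. By \eqref{e-compare},
$$
t_P=\frac{a(Q,E,\Theta_E)}{ee'}\ge\frac{a(R,\wt S,\Gamma)}{e'}-\ord_P\Xi\ge s_P-\ord_P\Xi.
$$
So $\ord_P\Xi\ge\frac1N-t_P$. Multiplying $\Xi$ by $c/(t+\frac1p)\ge1$, we obtain (ii) with $n=2N$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Isolating points and separating jets}

In this section we apply Proposition \ref{p-step} repeatedly, first to base loci and then to fibres.
For a point $z$ at which $H$ is Cartier, let $|mH|_z$ be the subsystem of members passing through $z$.
We say that $|mH|$ \emph{isolates} $z$ if $z\notin\Bs|mH|$, the system $|mH|_z$ is nonempty, and $z$ is an
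isolated point of $\Bs|mH|_z$.

\begin{prop}\label{p-isolate}
There is a natural number $a(d)$ such that, in Setup \ref{setup}, the system $|a(d)H|$ isolates every point of $Z^\circ$.
\end{prop}
\begin{proof}
Fix $z\in Z^\circ$. First we find $m_0$ depending only on $d$ with $h^0(m_0H)\ge2$.
In case (B) we can take $m_0=1$, by Theorem \ref{t-recent}(2).

In case (A), apply Proposition \ref{p-bir} to $(X,B+M)$, with $c=2d$ and $n=2$, where the nef part is the pullback of
$2dH-(K_X+B)$. Condition (i) holds by Lemma \ref{l-psef}. Since $H$ is integral and $a(P)\le1$ for prime divisors $P$
on $X$, the functions satisfying \eqref{e-adjoint} belong to $H^0(mH)$. This gives $m_0$.

Define $m_{i+1}=m_i\Phi(d,m_i)$. Taking powers of sections shows that $\Bs|m_{i+1}H|\subseteq\Bs|m_iH|$.
By Proposition \ref{p-step}, the smaller set contains no component through $z$ of the larger one.
So the dimension of the base locus at $z$ drops at each step, and $z\notin\Bs|m_dH|$.

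For $i\ge d$ let $F_i=\Bs|m_iH|_z$. The system $|m_iH|_z$ is nonempty, and $F_{i+1}\subseteq F_i$ as before.
Let $V$ be a component of $F_i$ through $z$ with $\dim V>0$. By Proposition \ref{p-step}, $|m_{i+1}H|$ is
birational on $V$. So the sections vanishing on $V$ form a subspace of codimension at least two, while those
vanishing at $z$ form a hyperplane. Hence $V\not\subseteq F_{i+1}$, and $\dim_zF_i$ drops until it is zero.
We can take $a(d)=m_{2d}$.
\end{proof}

The passage from isolation to jets is the standard one. We include it because $H$ is not Cartier everywhere.

\begin{lem}\label{l-jets}
Let $X,B,g,H$ be as in Setup \ref{setup}. Let $z_1,\dots,z_l$ be distinct points at which $H$ is Cartier,
and assume that $|aH|$ isolates each of them. Let $s_i\ge0$ be integers, with $s_i=0$ unless there is a point
over $z_i$ at which both $X$ and $g$ are smooth. Then
$$
H^0(Z,mH)\to\bigoplus_i\OO_Z(\rddown{mH})\otimes\OO_Z/\mm_{z_i}^{s_i+1}
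$$
is surjective for every integer $m>1+a\sum_i(d+1+s_i)$.
\end{lem}
\begin{proof}
If $z_j\in\Bs|aH|_{z_i}$, then $|aH|_{z_i}=|aH|_{z_j}$, since both are hyperplanes in $|aH|$.
So all the systems $|aH|_{z_i}$ are free on a punctured neighbourhood of each $z_j$.

For each $i$ take $2(d+1+s_i)$ general members of $|aH|_{z_i}$, and let $\Delta$ be half the sum of all these divisors.
Put $\Theta=B+g^*\Delta$. By Bertini's theorem, $(X,\Theta)$ is klt over the punctured neighbourhoods.
With the notation of Section 4, let
$$
\mathcal F=\rho_*\OO_Y(\rdup{m\rho^*H-\Theta_Y})\subseteq\OO_Z(\rddown{mH}).
$$
The inclusion is an equality on the punctured neighbourhoods. Moreover, $H^1(Z,\mathcal F)=0$ by
Theorem \ref{t-kollar}. Thus $H^0(Z,mH)$ surjects onto the direct sum of the stalks of
$\OO_Z(\rddown{mH})/\mathcal F$ at the $z_i$.

It remains to show that $\mathcal F\subseteq\mm_{z_i}^{s_i+1}$ near $z_i$, after trivializing $H$ there.
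A local section $u$ of $\mathcal F$ satisfies $\ord_Q(u)>-a(Q,X,\Theta)$ for every prime divisor $Q$ on $Y$
mapping to $z_i$. By the fact recalled before Lemma \ref{l-centre}, $(X,\Theta)$ is not lc over $z_i$.
So $u$ vanishes at $z_i$, which settles the case $s_i=0$.

If $s_i>0$, let $Q$ be given by the order of vanishing along the component of $g^{-1}(z_i)$ through a point where
$X$ and $g$ are smooth. We may assume that $Q$ lies on $Y$. Then $\ord_Q$ restricts to the order of vanishing at
$z_i$, and $a(Q,X,\Theta)\le d-(d+1+s_i)$. So $u\in\mm_{z_i}^{s_i+1}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main results}

We now deduce the statements of the introduction. The first two proofs use only case (A) of Setup \ref{setup}.

\begin{proof}[Proof of Theorem \ref{t-bpf} and Corollary \ref{c-seshadri}]
Let $a=a(d)$ and $k=\rdup{1/\lambda}\le2/\lambda$. The pair $(X,B)$ and the divisor $kH$ are as in case (A),
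and the $x_i$ lie in the corresponding set $Z^\circ$. By Proposition \ref{p-isolate}, $|akH|$ isolates each $x_i$.
Apply Lemma \ref{l-jets} to $H$, with $ak$ in place of $a$. Since $d+1+s_i\le(d+1)(s_i+1)$, the theorem holds with
$$
c(d)=2a(d+1)+2.
$$

For the corollary, take $\lambda=\min\{1,\ell(H,x)\}$, and let $\Gamma$ be any curve through $x$.
As $|akH|$ isolates $x$, some member of $|akH|_x$ does not contain $\Gamma$. This member is effective,
$\Q$-Cartier, and Cartier at $x$. Hence $akH\cdot\Gamma\ge\mult_x\Gamma$, which gives
$\varepsilon(H,x)\ge\lambda/(2a)\ge\lambda/c(d)$. The other inequality holds by definition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-polarized}]
Take a log resolution which is an isomorphism over the smooth locus of $X\setminus\Supp B$.
Replace $B$ by its birational transform plus the reduced exceptional divisor, and $M$ by its pullback.
Sections on the resolution push down to sections on $X$. So, after adding $1$ to $\Lambda$, we may assume that
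$(X,B)$ is log smooth.

We use the reduction at the start of the proof of \cite[Theorem 1.3]{BZ}, which rests on \cite[Theorem 8.1]{BZ}.
It gives a multiple $q$ of $r$, depending only on $\Lambda,d,r$, and a divisor $0\le\Delta\le B$ such that
$(X,\Delta)$ is klt, $q\Delta$ is integral, and $D=K_X+\Delta+M$ is big.

Write $D\sim_\Q A+G$ with $A$ ample and $G\ge0$. For a small rational $\epsilon>0$, the divisor $M+\epsilon A$ is
ample and $(X,\Delta+\epsilon G)$ is klt. So $(1+\epsilon)D\sim_\Q K_X+\Theta$ for a klt pair $(X,\Theta)$.
By \cite{BCHM}, an MMP followed by a birational contraction leads to its lc model $(Z,\Theta_Z)$, which is klt.

Let $H$ be the pushdown of $2qD$ to $Z$. It is ample and integral, $H-(K_Z+\Theta_Z)$ is ample, and
$H^0(Z,kH)=H^0(X,2qkD)$ for every natural number $k$. By Lemma \ref{l-mmp}, the map $X\bir Z$ is an isomorphism
near each point of $X^\circ$, and the images of these points lie on no rational curve.

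By Theorem \ref{t-bpf} with $\lambda=1$, for $k\ge2c(d)$ the system $|2qkD|$ is free on $X^\circ$ and
separates points and tangent vectors there. The divisor $\rddown{2qk(K_X+B+M)}-2qkD$ is effective and its support
misses $X^\circ$. So we can take $m(\Lambda,d,r)=4q\,c(d)$.

If $X$ is smooth and $B=M=0$, we apply Theorem \ref{t-bpf} directly to $H=K_Z$ on the canonical model $Z$.
This gives the conclusion for every $m\ge2c(d)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-iitaka}]
By Theorem \ref{t-recent}(1), an MMP $W\bir X$ ends with a terminal model on which $K_X$ is semi-ample.
Let $g\colon X\to Z$ be the contraction it defines, so that $\iota$ is the composite $W\bir X\to Z$.
By Lemma \ref{l-mmp}, $W\bir X$ is an isomorphism near each point lying on no rational curve, and the image of such a
point lies on no rational curve. In particular, $\iota$ is a morphism near such a point.

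By Theorem \ref{t-recent}(2), $|pK_X|$ has a member. It is effective and $\Q$-linearly equivalent to the pullback of an
ample divisor, so it equals $g^*H$ for an ample divisor $H$ on $Z$. If $Z$ is a point, then $pK_X\sim0$, and the
theorem holds for every multiple of $p$.

Otherwise we are in case (B) of Setup \ref{setup}, with $\iota(W^\circ)\subseteq Z^\circ$, and
$$
H^0(W,kpK_W)\cong H^0(X,kpK_X)\cong H^0(Z,kH)
$$
for every natural number $k$. Put $a=a(d)$ and $k_0=2a(d+1)+2$. By Proposition \ref{p-isolate} and Lemma \ref{l-jets},
for $k\ge k_0$ the system $|kH|$ is free at the points of $Z^\circ$ and separates points and tangent vectors there.
Near $W^\circ$, the system $|kpK_W|$ is the pullback of $|kH|$ by $\iota$. So the theorem holds with $m(d)=pk_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
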